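\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\Ma}{\mathcal{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\SSS}{\mathfrak{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
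\newcommand{\cW}{\mathcal{W}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Mixing for the stochastic 1D compressible NSE]{Unique ergodicity and exponential mixing for the stochastic one-dimensional compressible Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35R60, 37L40, 35Q35, 60H15}
\keywords{Compressible Navier--Stokes system, degenerate noise, invariant measure, exponential mixing}

\begin{abstract}
We study a viscous gas on an interval, with pressure $A^2\rho^\gamma$, stirred by a force that is white in time. We show that an invariant measure exists for every $\gamma\geq1$, every Mach number and every noise with $H^2$ profiles vanishing at the walls. For an open and dense set of noises the invariant measure is unique and attracts all solutions exponentially fast. This set contains all weak noises and all analytic noises, of any strength, whose profiles have no common interior zero. In particular, one Brownian motion suffices.
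\end{abstract}

\maketitle

\section{Introduction}
A viscous barotropic gas of unit mass, confined to $(0,1)$ and driven by a random body force, is governed in dimensionless variables by
\begin{align}
&\rho_t+(\rho u)_x=0,\label{eq:1}\\
&\dd(\rho u)+(\rho u^2+A^2\rho^\gamma)_x\,\dd t=u_{xx}\,\dd t+\rho\,\sigma\,\dd W,\label{eq:2}\\
&u(t,0)=u(t,1)=0.\label{eq:3}
\end{align}
Here $\rho$ is the density, $u$ is the velocity, $\gamma\geq1$, and $A>0$ is proportional to the inverse Mach number. The force is $\sigma\,\dd W=\sum_{j\geq1}\sigma_j(x)\,\dd W^j$, with independent Brownian motions $W^j$, and $\sigma=(\sigma_j)$ belongs to the Hilbert space
\[
\SSS=\Big\{\sigma:\ \sigma_j\in H^2\cap H^1_0,\quad \|\sigma\|_\SSS^2=\sum_j\|\sigma_j''\|_{L^2}^2<\infty\Big\}.
\]
We put $\|\sigma\|_{L^\infty}^2=\sup_x\sum_j\sigma_j(x)^2$. Strong solutions define a Markov semigroup $\{\Ma_t\}_{t\geq0}$ on
\[
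\XX=\Big\{(\rho,u)\in H^1\times H^1_0:\ \rho>0,\ \int_0^1\rho\,\dd x=1\Big\}.
\]
In this setting Coti Zelati, Glatt-Holtz and Trivisa \cite{CGT} constructed an invariant measure for $\gamma=1$. They left the case $\gamma>1$ open, and conjectured that the invariant measure is unique. Our first result settles the existence problem.

\begin{theorem}\label{thm:exist}
For all $\gamma\geq1$, $A>0$ and $\sigma\in\SSS$, the semigroup $\Ma_t$ has an invariant probability measure on $\XX$. Every such measure $\mu$ satisfies
\begin{equation}\label{eq:diss}
\int_\XX\Big[\gamma A^2\int_0^1\rho^{\gamma-3}\rho_x^2\,\dd x+\|u_x\|_{L^2}^2\Big]\dd\mu\leq\|\sigma\|_{L^\infty}^2,
\end{equation}
and $\int_\XX(\|\rho\|_{H^1}+\|1/\rho\|_{L^\infty})^\theta\,\dd\mu<\infty$ for some $\theta>0$.
\end{theorem}

For uniqueness we use a bracket condition, which does not involve $\gamma$, $A$ or the amplitude of the noise.

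\begin{definition}
Let $\cS(\sigma)$ be the smallest linear subspace of $H^1_0$ that contains every $\sigma_j$ and contains $(\sigma_jg)'$ whenever $g\in\cS(\sigma)\cap C^3[0,1]$. We call $\sigma$ \emph{saturating} if every function of bounded variation that is $L^2$-orthogonal to $\cS(\sigma)$ is a.e.\ constant.
\end{definition}

\begin{theorem}\label{thm:mix}
Let $\gamma\geq1$ and $A>0$. There is an open and dense set $\mathfrak M\subset\SSS$, containing $0$ and every saturating $\sigma$, with the following property. For $\sigma\in\mathfrak M$ the invariant probability measure $\mu$ is unique, and there is $c>0$ such that
\begin{equation}\label{eq:mix}
\Big|\Ma_t\varphi(\rho_0,u_0)-\int_\XX\varphi\,\dd\mu\Big|\leq C(\rho_0,u_0)\,\e^{-ct}
\end{equation}
for all $t\geq0$, all $(\rho_0,u_0)\in\XX$, and all $\varphi:\XX\to[-1,1]$ that are $1$-Lipschitz for the $L^\infty\times L^2$ metric. The factor $C(\rho_0,u_0)$ is bounded when $\|\log\rho_0\|_{H^1}+\|u_0\|_{L^2}$ is bounded.
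\end{theorem}

\begin{proposition}\label{prop:sat}
If those $\sigma_j$ that are real analytic on $[0,1]$ have no common zero in $(0,1)$, then $\sigma$ is saturating.
\end{proposition}

Thus \eqref{eq:mix} holds for the force $b\sin(\pi x)\,\dd W^1$ with any $b\in\RR$, for every force close to it in $\SSS$, and for sufficiently weak forces of any shape.

Invariant measures for compressible fluids are known in few cases. Besides \cite{CGT}, existence was proved for a discretized model in \cite{BFY}. It was recently proved for the damped Navier--Stokes--Korteweg system by Donatelli, Pescatore and Spirito \cite{DPS}, who allow $\gamma>1$ but rely on capillarity to control the vacuum. Stationary solutions, without a Markov structure, were constructed in \cite{BFHM,BFH} in higher dimensions and in \cite{KTT} for the damped Euler equations. We know of no earlier uniqueness or mixing theorem for \eqref{eq:1}--\eqref{eq:3} with $\sigma\neq0$, even for $\gamma=1$ and nondegenerate noise. Our proofs have four main ingredients.

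\medskip
\noindent$\bullet$ \emph{A comparison density.} The entropy of the effective velocity \cite{Kanel,MV}, on which \cite{CGT} rests, has a dissipation that degenerates near the vacuum when $\gamma>1$. We apply it instead to an auxiliary density, which lies above $\rho$ and is pushed away from zero. This gives exponential moments for the time integral of the maximal pressure.

\medskip
\noindent$\bullet$ \emph{A weight that controls the vacuum.} A stochastic form of the representation formula of Kazhikhov and Shelukhin \cite{KS} supplies a weight under which the degenerate damping of the effective velocity becomes uniform.

\medskip
\noindent$\bullet$ \emph{A metric adapted to the flow.} In variables of Andrews--Pego type \cite{Pego}, and with a supremum norm for the density, the solution map is $C^1$. Its Lipschitz constant involves no lower bound on $\rho$, and its derivative is a contraction plus a compact operator.

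\medskip
\noindent$\bullet$ \emph{Hypoellipticity for strong solutions.} Following the idea of Mattingly and Pardoux \cite{MP}, we produce brackets from quadratic variations. At most one direction escapes the noise, and we show that it is damped.

\medskip
The passage from the last two properties to mixing follows a known strategy. Hairer and Mattingly \cite{HM} compensated the unstable directions by a shift of a degenerate noise, and Kuksin, Nersesyan and Shirikyan \cite{KNS} showed that, for bounded noise, a qualitative density property is enough for this. Linearizations that are compact only modulo a contraction were treated by Chen, Xiang and Zhang \cite{CXZ} for bounded noise, and by Liu and Lu \cite{LL} and Liu, Lu and Shi \cite{LLS} for white noise. Since our norm is not Hilbertian and we do not prove that the noise has dense range, we give the coupling argument in full. Its last step is the weak Harris argument of \cite{HMS}.

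\subsection*{Extensions and further developments}
We do not settle the conjecture of \cite{CGT} for every $\sigma$: a closed, nowhere dense set of noises is left out. For trigonometric forces $\sigma_j=b_j\sin(\pi jx)$ the situation is easy to describe. Let $m=\gcd\{j:b_j\neq0\}$. If $m=1$, then $\sigma$ is saturating by Proposition \ref{prop:sat}. If $m>1$, the states with $\rho$ even and $u$ odd about the points $i/m$ form a proper invariant set, and our results apply only when $\sigma$ is small. Invariant sets of this kind can become transversally unstable in finite-dimensional models, which then have several invariant measures \cite{CH,HS}. We do not know whether this happens for $b\sin(2\pi x)\,\dd W^1$ with $b$ large.

\subsection*{Outline of the article}
Section \ref{sec:sol} contains the pathwise theory, the Lyapunov function and the continuous dependence estimate. Section \ref{sec:lin} studies the linearized flow and proves Proposition \ref{prop:sat}. Theorems \ref{thm:exist} and \ref{thm:mix} are proved in Section \ref{sec:inv}.

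\subsection*{Notation and conventions}
From now on $y$ is the mass coordinate, $\|\cdot\|$ is the norm of $L^2(\dd y)$, and $\int$ without limits means $\int_0^1\dd y$. We write $C^0=C[0,1]$, and $H^2_N$ for $H^2$ with Neumann conditions. Positive constants $c,C$ may depend on $\gamma$ and $A$, and they change from line to line. The letter $M$ stands for a continuous local martingale that may also change. A differential inequality is turned into an inequality for expectations by localization and Fatou's lemma.

\section{Existence and uniqueness of solutions}\label{sec:sol}
For $(\rho,u)\in\XX$, let $X$ be the inverse of $x\mapsto\int_0^x\rho\,\dd x'$. We keep the letter $u$ for $u\circ X$ and set
\[
v=X_y=\frac1{\rho\circ X},\quad h=\log v,\quad p=\pp(h):=A^2\e^{-\gamma h},\quad S=\frac{u_y}{v}-p,\quad w=u-h_y.
\]
Then $\int v=1$, and \eqref{eq:1}--\eqref{eq:2} become
\begin{equation}\label{eq:lag}
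X_t=u,\quad h_t=S+p,\quad \dd u=S_y\,\dd t+\sigma(X)\,\dd W,\quad \dd w=\gamma p\,(u-w)\,\dd t+\sigma(X)\,\dd W.
\end{equation}
We describe a state by $U=(q,u)$, where $q=\int_0^yw\,\dd y'$, in the Banach space
\[
B=\{q\in C^0:q(0)=0\}\times L^2,\qquad |U|=\|q\|_\infty+\|u\|.
\]
The function $h$ is recovered from $\int_0^yu\,\dd y'-q$ by adding the constant for which $\int\e^h=1$. The difference of two such functions vanishes somewhere, so
\begin{equation}\label{eq:osc}
\|h-h'\|_\infty\leq\osc(h-h')\leq2|U-U'|.
\end{equation}
We identify $\XX$ with $\{U\in B:q\in H^1,\ u\in H^1_0\}$, normed by $\|q\|_{H^1}+\|u\|_{H^1}$. Its closed balls are compact in $B$, and the state of rest is $U=0$. All the metrics on $\XX$ used in this paper give the same Borel sets, by the Lusin--Souslin theorem.

The path $\zeta=\sum_j\sigma_jW^j$ lies almost surely in $\ZZ_T=\{\zeta\in C([0,T];H^2\cap H^1_0):\zeta(0)=0\}$, and $\sigma(X)\,\dd W=\dd[\zeta(t,X)]-\zeta_x(t,X)u\,\dd t$. Let $\psi$ be a suitably normalized primitive of $u-\zeta(t,X)$, and let $r=\psi-h$. Then \eqref{eq:lag} is equivalent to the pathwise system
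\begin{equation}\label{eq:path}
\begin{gathered}
\psi_t=\e^{-h}\psi_{yy}+\zeta_x(t,X)+G,\qquad r_t=G,\qquad \psi_y|_{y=0,1}=0,\\
G=-\pp(h)-I,\qquad I=\int_0^y\zeta_x(t,X)\,u\,\dd y',\\
h=\psi-r,\qquad u=\psi_y+\zeta(t,X),\qquad X=\frac{\int_0^y\e^h\,\dd y'}{\int\e^h},
\end{gathered}
\end{equation}
with $\psi(0)=\int_0^yu_0\,\dd y'$ and $r(0)=\psi(0)-h_0$. This system conserves $\int\e^h$, and the state is
\begin{equation}\label{eq:state}
U_t=\Big(r-r|_{y=0}+\int_0^y\zeta(t,X)\,\dd y',\ \psi_y+\zeta(t,X)\Big).
\end{equation}
Put $\bW_T=L^2(0,T;H^2_N)\cap H^1(0,T;L^2)$ and $\bV=H^1\times C^0$.

\begin{theorem}\label{thm:wp}
Let $T>0$, $U_0\in B$ and $\zeta\in\ZZ_T$.
\begin{enumerate}[\rm(i)]
\item System \eqref{eq:path} has a unique solution in $\bW_T\times C^1([0,T];C^0)$, whose norm is bounded in terms of $T$, $|U_0|$ and $\|\zeta\|_{\ZZ_T}$. The solution, and the map $\Psi_T(U_0,\zeta)=U_T\in B$, are $C^1$ functions on $B\times\ZZ_T$.
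\item If $q_0\in H^1$, then $U_T\in\XX$, with norm bounded in terms of $T$, $\|q_0\|_{H^1}$, $\|u_0\|$ and $\|\zeta\|_{\ZZ_T}$.
\item If $U_0\in\XX$, then $h\in C([0,T];H^1)$ and $\psi_y\in C([0,T];H^1_0)\cap L^2(0,T;H^2)\cap H^1(0,T;L^2)$, with norms bounded in terms of $T$, $\|U_0\|_\XX$ and $\|\zeta\|_{\ZZ_T}$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $a(t,y)$ is measurable and lies between two positive constants, then $\psi\mapsto(\psi_t-a\psi_{yy},\psi(0))$ is an isomorphism from $\bW_T$ onto $L^2((0,T)\times(0,1))\times H^1$. To see this, test with $\psi_{yy}$ and use the method of continuity. Also, $\bW_T\subset C([0,T];H^1)\cap C^{1/4}([0,T];C^0)$.

The map $(f,X)\mapsto f\circ X\in L^2$ is $C^1$ for $f\in H^1$ and $X$ a $C^1$ diffeomorphism. Hence the right-hand sides of \eqref{eq:path} and \eqref{eq:state} are $C^1$ functions of $(\psi,r,\zeta)$. The linearization of \eqref{eq:path} in the direction $V=(\delta\psi,\delta r)$ is $\partial_tV=L(t)V$, where
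\begin{equation}\label{eq:lin}
\begin{gathered}
LV=\big(\e^{-h}(\delta\psi_{yy}-\psi_{yy}\delta h)+\zeta_{xx}(X)\xi+\delta G,\ \delta G\big),\qquad \delta G=\gamma p\,\delta h-\delta I,\\
\delta I=\int_0^y\big[\zeta_{xx}(X)\xi u+\zeta_x(X)(\delta\psi_y+\zeta_x(X)\xi)\big]\dd y'.
\end{gathered}
\end{equation}
Here $\delta h=\delta\psi-\delta r$, and the variation $\xi$ of $X$ obeys $\|\xi\|_\infty\leq C\|\delta h\|_{L^1}$. An integration by parts gives $\|\delta G\|_\infty\leq C(\|\delta\psi\|_\infty+\|\delta r\|_\infty)$. In a ball of the solution space, uniform norms move away from their initial values by $O(T^{1/4})$. So, after freezing the coefficient $\e^{-h}$ at $t=0$, the contraction principle gives a unique local solution, on a time interval that depends only on bounds for the data.

By the same linear theory and Gronwall's lemma, $\partial_tV=LV+F$ is uniquely solvable from any initial time, with
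\begin{equation}\label{eq:linest}
\|\delta\psi\|_{\bW_T}+\|\delta r\|_{H^1(0,T;C^0)}\leq C\big(\|V(0)\|_\bV+\|F\|_{L^2(0,T;L^2\times C^0)}\big).
\end{equation}
The implicit function theorem then gives the $C^1$ dependence.

For the global bounds, set
\begin{equation}\label{eq:pbar}
e(v)=A^2\int_1^v(1-s^{-\gamma})\,\dd s\geq0,\qquad \bar p=\int pv=A^2+(\gamma-1)\int e(v).
\end{equation}
Since $v_t=u_y$, we have
\[
\frac{\dd}{\dd t}\Big[\frac12\|\psi_y\|^2+\int e(v)\Big]+\int\frac{\psi_{yy}^2}{v}=-\int\zeta_x(X)\,(\psi_{yy}+pv+u\psi_y).
\]
Gronwall's lemma bounds $\|\psi_y\|$, $\|u\|$ and $\bar p$. The function $k=\int v\psi-r$ satisfies $|k-h|\leq\|\psi_y\|$ and
\[
k_t=p-\bar p-\int u\psi_y+I-\int vI=p+O(1).
\]
Thus $h$ is bounded below. Then $p$ is bounded, and so $h$ is bounded above. The linear theory now proves (i).

If $q_0\in H^1$, the equation for $r$ is an ordinary differential equation in $H^1$, and
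\begin{equation}\label{eq:ry}
r_y(t)=m_{0,t}\,r_y(0)+\int_0^tm_{s,t}\big(\gamma p\,\psi_y-\zeta_x(s,X)u\big)\dd s,\qquad m_{s,t}=\exp\Big(-\gamma\int_s^tp\,\dd t'\Big).
\end{equation}
Hence $h\in C([0,T];H^1)$. The function $f=\psi_y$ solves $f_t=\e^{-h}(f_{yy}-h_yf_y)+\zeta_{xx}(X)v+G_y$ with Dirichlet conditions. The last two terms are bounded in $L^2$, and $\|h_yf_y\|\leq C\|f_y\|^{1/2}\|f_{yy}\|^{1/2}$. Testing with $f_{yy}$ gives (iii). It also gives (ii), if we start from a time at which $\|\psi_{yy}\|$ is at most its average over $(0,T)$.
\end{proof}

For $U_0\in\XX$, changing variables back shows that this is the unique strong solution of \eqref{eq:1}--\eqref{eq:3}. It is adapted, and by uniqueness $\Ma_t\varphi(U_0)=\E\varphi(\Psi_t(U_0,\zeta))$ is a Markov semigroup. It is Feller on $B$ and leaves $\XX$ invariant.

\subsection{Energy estimates}
We use the quantities
\[
E=\frac12\|u\|^2+\int e(v),\qquad \cD_0=\int\frac{u_y^2}{v}=\|u_x\|^2_{L^2(\dd x)},\qquad \cR=1+\max_yp+\cD_0.
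\]
We have $\|u\|_\infty^2\leq\cD_0$ and $E\leq C\cR$. By It\^o's formula,
\begin{equation}\label{eq:energy}
\dd E+\cD_0\,\dd t=\frac12\sum_j\|\sigma_j(X)\|^2\dd t+\sum_j\Big(\int u\,\sigma_j(X)\Big)\dd W^j.
\end{equation}
In the next two propositions we fix $\mathsf s>0$. All functions and constants are uniform over $\|\sigma\|_\SSS\leq\mathsf s$, and the initial states lie in $\XX$.

\begin{proposition}\label{prop:lyap}
There are Borel functions $\cW,\cV\geq1$ on $\XX$, with $\cW\leq\cV^2$, and $\vartheta<1$ such that:
\begin{enumerate}[\rm(i)]
\item $\cW$ is bounded when $\|h\|_{H^1}+\|u\|$ is bounded, and $\|h\|_{H^1}+\|u\|+\|\e^{|h|}\|_\infty\leq C\cW^C$. A subset of $\XX$ is bounded if and only if $\cV$ is bounded on it.
\item $\E\cW(U_t)\leq\e^{-ct}\cW(U_0)+C$ for $t\geq0$, and $\E\cV(U_t)^2\leq C\e^{-ct}\cW(U_0)+C$ for $t\geq1$.
\item $\E\cV(U_n)\leq\vartheta\cV(U_0)+C$ for all integers $n\geq1$.
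\item $\E\big[\exp\big(c\int_0^1\cR\,\dd t\big)\cV(U_1)^2\big]\leq C\cV(U_0)^2$.
\end{enumerate}
\end{proposition}

For two solutions $U_t,U_t'$ we write $\Delta_t=1\wedge|U_t-U_t'|$ and $\Sigma_t=\cV(U_t)+\cV(U_t')$.

\begin{proposition}\label{prop:lip}
There is $\alpha_0\in(0,1/2]$ such that any two solutions driven by the same noise satisfy
\[
\E\big[\Delta_1^{\alpha_0}\Sigma_1\big]\leq C\Delta_0^{\alpha_0}\Sigma_0.
\]
\end{proposition}

We prove Proposition \ref{prop:lyap} in three steps.

\subsubsection{The comparison density}
Fix a smooth function $\omega$ with $\omega=0$ on $(-\infty,0]$, $0\leq\omega'\leq1$, and $\omega'=1$ on $[1,\infty)$. Given $H_0\in H^1$ with $H_0\leq h_0$, define $H$ by
\[
H_t=S+P-\omega(H),\qquad P=\pp(H).
\]
The difference $h-H$ solves the ordinary differential equation $(h-H)_t=\pp(h)-\pp(H)+\omega(H)$. The right-hand side is nonnegative when $H=h$, and it is at most $\omega(h)$ when $H\leq h$. So $H$ exists globally in $H^1$, and $H\leq h$, that is, $P\geq p$.

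The function $z=u-H_y$ satisfies $\dd z=(\gamma P+\omega'(H))H_y\,\dd t+\sigma(X)\,\dd W$, and $\gamma P+\omega'(H)\geq c(1+P)$. Therefore
\begin{equation}\label{eq:z}
\frac12\dd\|z\|^2\leq\Big[-c\int(1+P)H_y^2+\int Pu_y+\|H_y\|\|u\|+C\Big]\dd t+\sum_j\Big(\int z\,\sigma_j(X)\Big)\dd W^j.
\end{equation}
To cancel $\int Pu_y$, let
\[
F(H)=A^2\e^{-H}\int_H^0\e^{(1-\gamma)s}\,\dd s,\qquad\text{so that}\quad F+F'=-\pp.
\]
Using $v_t=vh_t=u_y$, we find
\[
\frac{\dd}{\dd t}\int vF(H)=-\int Pu_y+\int vF'(H)\big(P-p-\omega(H)\big).
\]
Where $H\leq0$ we have $\omega(H)=0$ and $F'(H)\leq-P$. Where $H\geq0$ we have $0\leq P-p\leq P\leq A^2$ and $|F(H)|\leq A^2H\e^{-H}$. In both cases $F'(H)(P-p-\omega(H))\leq C-P(P-p)$. For a large constant $C_1$, put
\[
\cG=C_1(1+E)+\frac12\|z\|^2+\int vF(H),\qquad \cD=1+\cD_0+\int(1+P)H_y^2+\int vP(P-p).
\]
Then $\cG\geq1+E+\frac12\|z\|^2$. Adding \eqref{eq:energy} and \eqref{eq:z}, we get
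\begin{equation}\label{eq:G}
\dd\cG\leq(C-c\cD)\,\dd t+\dd M,\qquad \dd\langle M\rangle\leq C(\|u\|^2+\|z\|^2)\,\dd t\leq C\cD\,\dd t.
\end{equation}

We also need the bounds
\begin{equation}\label{eq:GD}
\cR\leq C\cD,\qquad \cG\leq C\cD^2,\qquad \min h\geq-C\sqrt\cG.
\end{equation}
Since $|(\sqrt P)_y|=\frac\gamma2\sqrt P|H_y|$, we have $\max P\leq2\min P+C\cD$. Suppose that $\min P\geq2^{\gamma+1}A^2$. Then $p\leq P/2$ on the set $\{v\geq1/2\}$, over which the integral of $v$ is at least $1/2$. So $(\min P)^2\leq4\int vP(P-p)$. In all cases, therefore, $\max p\leq\max P\leq C\cD$. This proves the first bound, and the second follows from $F(H)\leq C(1+P)^2$. For the third, note that $\|H_y\|\leq C\sqrt\cG$. If $\max H\leq0$, then $A^2(\max H)^2\leq\int vF(H)\leq\cG$. Hence $h\geq H\geq-C\sqrt\cG$.

For small $\eta>0$, It\^o's formula, \eqref{eq:G} and the second bound in \eqref{eq:GD} give
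\begin{equation}\label{eq:expG}
\dd\e^{\eta\cG}\leq\big(C-c\cD\,\e^{\eta\cG}\big)\dd t+\dd M,\qquad \dd\langle M\rangle\leq C\cD\,\e^{2\eta\cG}\dd t.
\end{equation}

\subsubsection{Control of the vacuum}
Let $\phi=\int_0^yu\,\dd y'$ and $k=h-\phi+\int v\phi$, so that $|k-h|\leq\|u\|$. With $N_j=\int_0^y\sigma_j(X)\,\dd y'$ we have $\dd\phi=(S-S|_{y=0})\,\dd t+\sum_jN_j\,\dd W^j$. Since $\int vS=-\bar p$ and $\int v_t\phi=-\|u\|^2$, it follows that
\[
\dd k=\big(p-\bar p-\|u\|^2\big)\dd t-\sum_j\Gamma_j\,\dd W^j,\qquad \Gamma_j=N_j-\int vN_j,\qquad \sum_j\Gamma_j^2\leq\|\sigma\|_{L^\infty}^2\leq\mathsf s^2.
\]
Fix $\eps\in(0,1/2]$ with $\eps\mathsf s^2\leq A^2/4$. By \eqref{eq:lag}, the drift of $\e^{\eps k}(1+w^2)$ is $\e^{\eps k}$ times
\[
(1+w^2)\Big[\eps(p-\bar p-\|u\|^2)+\frac{\eps^2}2\sum_j\Gamma_j^2\Big]+2\gamma p\,w(u-w)+\sum_j\sigma_j(X)^2-2\eps w\sum_j\Gamma_j\sigma_j(X).
\]
Now $\bar p\geq A^2$ by \eqref{eq:pbar}, and $2w(u-w)\leq u^2-w^2$. The expression above is thus at most
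\[
-\tfrac12\eps A^2(1+w^2)+p(\eps+\gamma u^2)+2\mathsf s^2.
\]
Moreover, $\e^{\eps k}\leq\e^{\|u\|}v^\eps$, $\int v^\eps\leq1$ and $v^\eps p\leq A^2+p$. Hence $\cK=\int\e^{\eps k}(1+w^2)$ satisfies
\begin{equation}\label{eq:K}
\dd\cK\leq\big(-c\cK+C\e^{2\|u\|}\cR\big)\dd t+\dd M,\qquad \dd\langle M\rangle\leq C\cK^2\,\dd t.
\end{equation}

\subsubsection{The Lyapunov function}
We have $\e^{2\|u\|}\cR\leq C\cD\e^{\eta\cG}$. By \eqref{eq:expG} and \eqref{eq:K}, for small $a>0$ the function $\cL=\e^{\eta\cG}+a\cK$ satisfies
\[
\dd\log\cL\leq(C/\cL-c)\,\dd t+\dd M,\qquad \dd\langle M\rangle\leq C\cD\,\dd t.
\]
Put $\cF=\cG+b\log\cL$, with $b$ so large that the term $-bc$ absorbs the constant in \eqref{eq:G}. Then $\dd\cF\leq(C/\cL-c\cD)\,\dd t+\dd M$, again with $\dd\langle M\rangle\leq C\cD\,\dd t$. For small $\theta>0$ we have $\e^{\theta\cF}\leq\cL$, and so
\[
\dd\e^{\theta\cF}\leq\big(C-c\cR\,\e^{\theta\cF}\big)\dd t+\dd M.
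\]
Define $\cW(U)$ as the infimum of $\e^{\theta\cF}$ over all $H\in H^1$ with $H\leq h$. It is upper semicontinuous on $\XX$, as one sees by using $h-H$ as the parameter. Taking expectations, and then the infimum over $H_0$, we obtain the first part of (ii) and
\begin{equation}\label{eq:expW}
\E\Big[\exp\Big(c\int_0^1\cR\,\dd t\Big)\cW(U_1)\Big]\leq C\cW(U_0).
\end{equation}
The choice $H=h$ gives the upper bound on $\cW$ in (i). The lower bound follows from \eqref{eq:GD} and
\[
\|w\|^2\leq\cK\,\e^{\|u\|-\min h},\qquad \|h_y\|\leq\|u\|+\|w\|,\qquad \max\sqrt v\leq1+\tfrac12\int\sqrt v\,|h_y|\leq1+\tfrac12\|h_y\|.
\]

It remains to include the $H^1$ norm of $u$. By Theorem \ref{thm:wp}(ii) there are numbers $R_i\uparrow\infty$ such that $\Prb(\|u(1)\|_{H^1}>R_i)\leq2^{-i}$ whenever $\cW(U_0)\leq2^i$. Let $\Theta(U)=\#\{i\geq1:\|u\|_{H^1}>R_i\}$. Then
\[
\big(\E\,\Theta(U_1)^2\big)^{1/2}\leq C(1+\log\cW(U_0)).
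\]
Set $\cV=(\cW+\Theta)^{1/2}$. Then (i) holds, and the second part of (ii) follows from the Markov property at time $t-1$. We also get $\E\cV(U_1)^2\leq\vartheta^2\cW(U_0)+C$ for some $\vartheta<1$, which gives (iii) by Jensen's inequality and iteration. Finally, (iv) follows from \eqref{eq:expW}, with $c$ halved, and the Cauchy--Schwarz inequality. This proves Proposition \ref{prop:lyap}.\qed

\subsection{Continuous dependence of solutions}
We now prove Proposition \ref{prop:lip}. Let $\delta$ denote the difference between a quantity for $U$ and the same quantity for $U'$, and compute $\cR$, $E$ and $\bar p$ along $U$. We claim that
\begin{equation}\label{eq:liprand}
\Delta_1\leq\Delta_0\exp\Big(C\int_0^1\cR\,\dd t+\Xi\Big),\qquad \Xi\geq0,\quad \E\e^\Xi\leq C.
\end{equation}
Given this, the Cauchy--Schwarz inequality and Proposition \ref{prop:lyap}(iv) yield $\E[\Delta_1^{\alpha_0}\cV(U_1)]\leq C\Delta_0^{\alpha_0}\cV(U_0)$ for small $\alpha_0$. Exchanging $U$ and $U'$ then finishes the proof.

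We may assume $0<\Delta_0<1/2$. We work on $[0,t_*]$, where $t_*$ is the minimum of $1$ and the first time at which $\|\delta h\|_\infty=1$. On this interval $v$ and $v'$ are comparable, and
\[
|\delta p|\leq Cp\|\delta h\|_\infty,\qquad \int v'\,\delta(1/v)^2u_y^2\leq C\cD_0\|\delta h\|_\infty^2,\qquad \sum_j\|\delta(\sigma_j(X))\|^2\leq C\|\delta h\|_\infty^2.
\]
Let $N=\sum_j\int_0^tN_j\,\dd W^j$, and normalize the velocity potential by $\phi=\int_0^yu_0\,\dd y'+\int_0^tS\,\dd s+N$. Then $\phi_y=u$ and $\dd(\phi-h)=-p\,\dd t+\dd N$. Split $\delta\phi=\phi_1+\phi_2$, where $\phi_1(0)=0$ and, with Neumann conditions,
\[
\partial_t\phi_1=\frac{\phi_{1,yy}}{v'}-\delta p,\qquad \dd\phi_2=\Big(\frac{\phi_{2,yy}}{v'}+\delta(1/v)\,u_y\Big)\dd t+\dd\,\delta N.
\]
The maximum principle gives $\|\phi_1(t)\|_\infty\leq\int_0^t\|\delta p\|_\infty\dd s$. Put
\[
Y=\Big(2\Delta_0+4\int_0^t\|\delta p\|_\infty\,\dd s\Big)^2+\|\phi_{2,y}\|^2+\|\delta N_y\|^2.
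\]
Writing $\delta h=\phi_1+\phi_2-\delta(\phi-h)$ and using the first inequality in \eqref{eq:osc}, we get $\|\delta h\|_\infty^2\leq3Y$. Likewise $\|\delta q\|_\infty^2\leq3Y$. It\^o's formula and the three bounds above give $\dd Y\leq C\cR Y\,\dd t+\dd M$, with $\dd\langle M\rangle\leq CY^2\dd t$. Hence
\[
\sup_{[0,t_*]}Y\leq5\Delta_0^2\exp\Big(C\int_0^1\cR\,\dd t+\Xi_1\Big),
\]
where $\Xi_1$ is the supremum of a martingale with bounded quadratic variation.

Testing the equation for $\phi_1$ with $\phi_{1,yy}$ gives
\[
\|\phi_{1,y}(t)\|^2\leq\int_0^t\!\!\int v'\,\delta p^2\,\dd s\leq C\sup_{[0,t_*]}Y\cdot\sup_{[0,1]}\bar p\cdot\int_0^1\cR\,\dd s.
\]
Let $M$ be the martingale in \eqref{eq:energy}, and let $\Xi_2=\sup_t(|M_t|-\langle M\rangle_t)$, so that $\Prb(\Xi_2>x)\leq2\e^{-2x}$. Compare $E(t)$ with $E(s)$ by \eqref{eq:energy} and average over $s\in[0,1]$. Since $E\leq C\cR$ and $\dd\langle M\rangle\leq C\cR\,\dd t$, we obtain $\sup_{[0,1]}E\leq C\int_0^1\cR\,\dd t+2\Xi_2$. By \eqref{eq:pbar}, this also bounds $\sup\bar p$. As $\int_0^1\cR\,\dd t\geq1$, we conclude that
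\[
2|U_{t_*}-U'_{t_*}|\leq\Delta_0\exp\Big(C\int_0^1\cR\,\dd t+\Xi\Big),\qquad \Xi=\tfrac12(\Xi_1+\Xi_2).
\]
If $t_*=1$, this is \eqref{eq:liprand}. If $t_*<1$, the left-hand side is at least $1$ by \eqref{eq:osc}, and \eqref{eq:liprand} holds again.\qed

\section{The linearized flow}\label{sec:lin}
Fix $U_0\in\XX$ and an integer $n\geq1$. For $f\in L^2(0,n;\ell^2)$, let $\zeta^{\sigma,f}(t)=\sum_j\sigma_j\int_0^tf_j\,\dd s$ be the corresponding Cameron--Martin path. With $m_{s,t}$ as in \eqref{eq:ry}, put
\[
\kappa_n=\max_ym_{0,n}\in(0,1).
\]
Let $\tau\in(0,1]$ be the solution of $\tau+\sup_{t\leq\tau}\|\zeta(t)\|_{H^2}=1$. Both $\kappa_n$ and $\tau$ are continuous functions of $\zeta\in\ZZ_n$. The main result of this section says that finitely many shifts of the noise almost cancel any perturbation of the initial state.

\begin{proposition}\label{prop:control}
Let $\sigma$ be saturating. There is $C_*$, depending on $U_0$ but not on $n$, such that for almost every $\zeta$ there is a finite set $\mathcal N\subset L^2(0,n;\ell^2)$ with
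\[
\sup_{|\dot U|=1}\ \min_{f\in\mathcal N}\big|D\Psi_n(U_0,\zeta)(\dot U,\zeta^{\sigma,f})\big|\leq C_*\kappa_n/\tau.
\]
Moreover, $\E[\kappa_n/\tau]\to0$ as $n\to\infty$.
\end{proposition}

Let $J_{s,t}$ be the propagator of \eqref{eq:lin} on $\bV$. Let $\iota:B\to\bV$ be the derivative of the map $U_0\mapsto(\psi(0),r(0))$, and let $Q:\bV\to B$ be the derivative of \eqref{eq:state} at $t=n$, namely
\[
QV=\Big(\delta r-\delta r|_{y=0}+\int_0^y\zeta_x(X)\xi\,\dd y',\ \delta\psi_y+\zeta_x(X)\xi\Big).
\]
Then $D_U\Psi_n=QJ_{0,n}\iota$. The propagator conserves $\int v\,\delta h$, which vanishes on the range of $\iota$. It also fixes the constant vector $(1,1)$, and $Q(1,1)=0$.

\subsection{A compactness property}
\begin{lemma}\label{lem:compact}
For every $\zeta\in\ZZ_n$ we have $D_U\Psi_n=\mathsf M+\mathsf K$, where $\mathsf M(\dot q,\dot u)=(m_{0,n}\dot q,0)$ has norm at most $\kappa_n$ and $\mathsf K$ is compact on $B$.
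\end{lemma}

\begin{proof}
Let $(\dot q,\dot u)$ range over the unit ball. By \eqref{eq:linest}, $\delta\psi$ is bounded in $\bW_n$, hence relatively compact in $L^2(0,n;H^1)$. Also $\xi(n)$ is bounded in $C^1[0,1]$. Next,
\[
\delta r(n)=m_{0,n}\,\delta r(0)+\int_0^nm_{t,n}(\gamma p\,\delta\psi-\delta I)\,\dd t.
\]
Here $\delta r(0)-\dot q$ is a bounded constant. The integral is bounded in $H^1$, because $\delta\psi$ and $\delta I$ are bounded in $L^2(0,n;H^1)$. So the first component of $\mathsf K$ is compact.

If $\chi$ is the difference of two of the functions $\delta\psi$, then testing with $\chi_{yy}$ gives $\frac{\dd}{\dd t}\|\chi_y\|^2\leq C$. Therefore
\[
\|\chi_y(n)\|^2\leq\eps^{-1}\int_{n-\eps}^n\|\chi_y\|^2\dd t+C\eps.
\]
A sequence of functions $\delta\psi$ that converges in $L^2(0,n;H^1)$ thus has $\delta\psi_y(n)$ convergent in $L^2$.
\end{proof}

\subsection{The range of the noise}
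Let $\mathcal Af=D_\zeta\Psi_n(U_0,\zeta)\,\zeta^{\sigma,f}$.

\begin{lemma}\label{lem:range}
Let $\sigma$ be saturating. For almost every $\zeta$, every $\ell\in B^*$ that annihilates the range of $\mathcal A$ satisfies $\|\ell\circ D_U\Psi_n\|\leq C\kappa_n\tau^{-1}\|\ell\|$, where $C$ depends only on $U_0$, $\gamma$ and $A$.
\end{lemma}

\begin{proof}
\emph{Step 1: the null set.} Let $\mathcal H=H^2\cap H^1_0$. Almost surely, for every continuous $\lambda:[0,n]\to\mathcal H^*$,
\begin{equation}\label{eq:qv}
\frac1\eps\int_0^{n-\eps}\lambda_t\big(\zeta(t+\eps)-\zeta(t)\big)^2\dd t\to\sum_j\int_0^n\lambda_t(\sigma_j)^2\,\dd t\qquad\text{as }\eps=2^{-i}\to0.
\end{equation}
Indeed, for fixed $\lambda$ the mean converges and the variance is $O(\eps)$, so the Borel--Cantelli lemma applies. For the same reason $\eps^{-1}\int_0^{n-\eps}\|\zeta(t+\eps)-\zeta(t)\|^2_{H^2}\dd t$ stays bounded. Separability then gives \eqref{eq:qv} for all $\lambda$ at once. Fix such a $\zeta$; the rest of the proof is deterministic. Let $\|\ell\|=1$. In Steps 2 and 3, constants may depend on $\zeta$, $n$ and $g$.

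\emph{Step 2: the adjoint solution.} Put $\ell_t=\ell\circ QJ_{t,n}\in\bV^*$. By Duhamel's formula and \eqref{eq:linest}, the functional $F_1\mapsto\int_0^n\ell_t(F_1(t),0)\,\dd t$ extends boundedly to $L^2((0,n)\times(0,1))$. Hence, for a.e.\ $t$,
\[
\ell_t(f_1,f_2)=\int a_tf_1+\int_{[0,1]}f_2\,\dd\nu_t,
\]
where $a\in L^2(0,n;L^2)$ and the $\nu_t$ are uniformly bounded measures. With $\ell_t$ extended in this way to $L^2\times C^0$, Duhamel's formula reads
\begin{equation}\label{eq:duh}
\frac{\dd}{\dd t}\ell_t(V(t))=\ell_t(\partial_tV-LV)\qquad\text{for }V\in\bW_n\times H^1(0,n;C^0).
\end{equation}
Let $\|\cdot\|_*$ be the dual norm of $H^2\times C^0$. We claim that
\begin{equation}\label{eq:timereg}
\|\ell_{t+\eps}-\ell_t\|_*\leq C\eps^{1/4},\qquad \int_0^{n-\eps}\|\ell_{t+\eps}-\ell_t\|_*^2\,\dd t\leq C\eps^{3/2}.
\end{equation}
Take $(f_1,f_2)$ in the unit ball of $H^2\times C^0$. Cutting off $f_1'(0)y$ and $f_1'(1)(y-1)$ at distance $\sqrt\eps$ from the respective endpoints gives a function $\tilde f$ with $f_1-\tilde f\in H^2_N$ and $\|\tilde f\|_{H^i}\leq C\eps^{3/4-i/2}$ for $i=0,1,2$. By Theorem \ref{thm:wp}(iii), $L(t)$ is uniformly bounded from $H^2_N\times C^0$ to $L^2\times C^0$. So \eqref{eq:duh}, applied to the constant path $(f_1-\tilde f,f_2)$, gives
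\[
|(\ell_{t+\eps}-\ell_t)(f_1,f_2)|\leq C\eps^{-1/4}\int_t^{t+\eps}(1+\|a_s\|)\,\dd s+|(\ell_{t+\eps}-\ell_t)(\tilde f,0)|.
\]
The last term is at most $C\eps^{1/4}$, and for a.e.\ $t$ it is at most $C\eps^{3/4}(\|a_t\|+\|a_{t+\eps}\|)$. This proves \eqref{eq:timereg}. In particular $t\mapsto\ell_t$ is weak-$*$ continuous in $\bV^*$.

\emph{Step 3: brackets.} For a function $g(x)$, the vector
\[
\be_t(g)=\Big(\int_0^yg(X(t))\,\dd y',\ \int_0^yg(X(t))\,\dd y'\Big)
\]
changes the velocity by $g$ and leaves the density unchanged. Let $\Lambda_t(g)=\ell_t(\be_t(g))$, which is continuous in $t$. For $g\in\mathcal H$, formula \eqref{eq:lin} gives
\begin{equation}\label{eq:bracket}
\partial_t\be_t(g)-L\be_t(g)=\bb_t(g):=(-g'(X),0)+\be_t(g'u+\zeta_xg),
\end{equation}
where $u$ is read as a function of $x$. By \eqref{eq:duh}, $\Lambda_t(g)$ is $C^1$ in $t$, with derivative $\ell_t(\bb_t(g))$.

The derivative $V$ of $(\psi,r)$ in the direction $\dot\zeta=\zeta^{\sigma,f}$ solves $\partial_tV=LV-\bb_t(\dot\zeta(t))$ with $V(0)=0$. So $\hat V=V+\be_t(\dot\zeta(t))$ solves $\partial_t\hat V=L\hat V+\sum_jf_j\,\be_t(\sigma_j)$, and $\mathcal Af=Q\hat V(n)$ by \eqref{eq:state}. Hence
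\[
\ell(\mathcal Af)=\sum_j\int_0^n\Lambda_t(\sigma_j)f_j(t)\,\dd t,
\]
and our hypothesis says that $\Lambda_t(\sigma_j)\equiv0$ for all $j$.

Suppose now that $\Lambda_t(g)\equiv0$ for some $g\in C^3\cap H^1_0$. Inserting $u=\psi_y+\zeta(t,X)$ in \eqref{eq:bracket}, we get
\[
\ell_t(Z_t)+\lambda_t(\zeta(t))=0,\qquad Z_t=(-g'(X),0)+(1,1)\int_0^yg'(X)\psi_y\,\dd y',\qquad \lambda_t(\varphi)=\Lambda_t((g\varphi)').
\]
By Theorem \ref{thm:wp}(iii), $Z$ is bounded in $H^2\times C^0$ and $\partial_tZ\in L^2(0,n;\bV)$. The operator $\varphi\mapsto\be_t((g\varphi)')$ is uniformly bounded from $\mathcal H$ to $H^2\times C^0$, and it is Lipschitz in $t$ as an operator into $\bV$. By \eqref{eq:timereg}, $\lambda$ is therefore continuous in $\mathcal H^*$, and the increments over time $\eps$ of both $\ell_t(Z_t)$ and $\lambda_t$ are $O(\eps^{3/4})$ in $L^2(\dd t)$. It follows that
\[
\int_0^{n-\eps}\lambda_t\big(\zeta(t+\eps)-\zeta(t)\big)^2\dd t\leq C\eps^{3/2}.
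\]
By \eqref{eq:qv}, $\Lambda_t((g\sigma_j)')\equiv0$ for all $j$. We conclude that $\Lambda_t$ vanishes on $\cS(\sigma)$ for every $t$.

\emph{Step 4: the remaining direction.} For a.e.\ $t$ we have
\[
\Lambda_t(g)=\int\beta_t\,g(X),\qquad \beta_t(y)=\int_y^1a_t\,\dd y'+\nu_t((y,1]).
\]
The function $(\beta_t/v)\circ X^{-1}$ has bounded variation and is orthogonal to $\cS(\sigma)$. By saturation it equals a constant $b(t)$. By continuity in $t$,
\begin{equation}\label{eq:const}
\Lambda_t(g)=b(t)\int_0^1g\,\dd x\qquad\text{for all }t\text{ and all }g\in L^2,
\end{equation}
and $b\in C^1[0,n]$. Letting $y\uparrow1$ gives $b(t)\,v(t,1)=\nu_t(\{1\})$ for a.e.\ $t$.

To estimate this atom, take continuous $\chi_i$ with $0\leq\chi_i\leq1$ and $\chi_i(1)=1$, supported in $[1-1/i,1]$. The path $s\mapsto(0,m_{t,s}\chi_i)$ solves \eqref{eq:lin} up to a source that tends to $0$ in $L^2(t,n;L^2\times C^0)$. Indeed, the associated $\xi$ tends to $0$ uniformly, and $\psi_{yy}\chi_i\to0$ in $L^2$. By \eqref{eq:linest}, $QJ_{t,n}(0,\chi_i)-(m_{t,n}\chi_i,0)\to0$ in $B$. So $|\nu_t(\{1\})|\leq m_{t,n}(1)\leq\kappa_n/m_{0,t}(1)$.

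On $[0,\tau]$ we have $\|\zeta\|_{H^2}\leq1$, so on this interval the bounds of Theorem \ref{thm:wp} and \eqref{eq:linest} depend only on $U_0$. The same is true of all constants below. Thus $|b|\leq C\kappa_n$ on $[0,\tau]$, and by the mean value theorem there is $t\in(0,\tau)$ with $|b'(t)|\leq C\kappa_n/\tau$. Fix this $t$.

Let $V=(\delta\psi,\delta r)\in H^1\times H^1$ satisfy $\int v\,\delta h=0$, and write $V=(\delta h,0)+(\delta r,\delta r)$. We have $\delta h=g'(X)$ for some $g\in\mathcal H$. By \eqref{eq:bracket}, \eqref{eq:const} and $\ell_t(1,1)=0$,
\[
\ell_t(\delta h,0)=b\int_0^1(g'u+\zeta_xg)\,\dd x-b'\int_0^1g\,\dd x,\qquad \ell_t(\delta r,\delta r)=b\int v\,\delta r_y=b\Big([v\,\delta r]_0^1-\int v_y\,\delta r\Big).
\]
Hence $|\ell_t(V)|\leq C\kappa_n\tau^{-1}\|V\|_\bV$. By density this holds for all $V\in\bV$ with $\int v\,\delta h=0$. Since $\ell\circ D_U\Psi_n=\ell_t\circ J_{0,t}\iota$, the lemma follows.
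\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:control}]
By Lemma \ref{lem:range} and the Hahn--Banach theorem, $D_U\Psi_n\dot U$ lies within distance $C\kappa_n/\tau$ of the range of $\mathcal A$ whenever $|\dot U|=1$. By Lemma \ref{lem:compact}, these vectors are covered by finitely many balls of radius $2\kappa_n$ centered at such vectors. Choosing one control $f$ for each center gives $\mathcal N$.

By Proposition \ref{prop:lyap}(ii) and Fatou's lemma, $\liminf_nn^{-1}\int_0^n\cW(U_t)\,\dd t<\infty$ almost surely. Since $\min_yp\geq c\cW^{-C}$, Jensen's inequality gives $\int_0^\infty\min_yp\,\dd t=\infty$. So $\kappa_n\to0$ almost surely. Finally, $\Prb(\tau<t)\leq\Prb(\sup_{s\leq t}\|\zeta(s)\|_{H^2}>1/2)\leq Ct^2$ for $t\leq1/2$. Hence $\E\tau^{-1}<\infty$, and dominated convergence applies.
\end{proof}

\subsection{The unforced system}
\begin{lemma}\label{lem:free}
Let $\mathcal C$ be a closed ball of $\XX$.
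\begin{enumerate}[\rm(i)]
\item There is $R_1$ with the following property. For every $\eps>0$ there are $n$ and $\eps'>0$ such that $|\Psi_n(U,\zeta)|\leq\eps$ and $\|\Psi_n(U,\zeta)\|_\XX\leq R_1$ whenever $U\in\mathcal C$ and $\|\zeta\|_{\ZZ_n}\leq\eps'$.
\item For every $U\in\XX$, $\|D_U\Psi_n(U,0)\|\to0$ as $n\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{prop:lyap} with $\sigma=0$, the unforced orbits starting in $\mathcal C$ stay in a closed ball of $\XX$, which is compact in $B$. The energy $E$ is continuous on $B$ and nonincreasing. On an $\omega$-limit set it is constant, so there $u\equiv0$ by \eqref{eq:energy}, then $p_y\equiv0$, and so $U=0$. Thus $E(\Psi_n(U,0))\downarrow0$, uniformly on $\mathcal C$ by Dini's theorem. As $E$ vanishes only at $0$, compactness shows that $\Psi_n(U,0)\to0$ uniformly on $\mathcal C$. Continuity then gives the first bound in (i).

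For the second bound, use \eqref{eq:ry} at $t=n-1$. The first term has norm at most $\|q_{0,y}\|$. The second term is a continuous $L^2$-valued function on $B\times\ZZ_n$, and on $\mathcal C\times\{0\}$ it is bounded independently of $n$. So for small $\eps'$ the quantity $\|q\|_{H^1}+\|u\|$ at time $n-1$ is bounded independently of $n$. Now apply Theorem \ref{thm:wp}(ii) on $[n-1,n]$.

For (ii), since $\Psi_n(U,0)\to0$ and $\Psi_1$ is $C^1$, it suffices to show that $D_U\Psi_1(0,0)$ has spectral radius less than $1$. By Lemma \ref{lem:compact}, its spectrum outside the disc of radius $\e^{-\gamma A^2}$ consists of isolated eigenvalues. The linearization at rest is $\delta h_t=\delta u_y$, $\delta u_t=\delta u_{yy}+\gamma A^2\delta h_y$, with $\int\delta h=0$. Expanding $\delta h$ in cosines and $\delta u$ in sines shows that every eigenvalue has the form $\e^z$, where $z^2+\pi^2i^2z+\gamma A^2\pi^2i^2=0$ for some integer $i\geq1$. All these roots have negative real part.
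\end{proof}

\subsection{Saturating noises}
\begin{proof}[Proof of Proposition \ref{prop:sat}]
We use only the analytic profiles $\sigma_j$. Let $\mathfrak g$ be the Lie algebra of vector fields on $[0,1]$ that they generate. The operators $T_fg=(fg)'$ satisfy $[T_f,T_{\tilde f}]=T_{[f,\tilde f]}$. So the analytic elements of $\cS(\sigma)$ form a space that is invariant under $T_f$ for all $f\in\mathfrak g$. Let $\mathcal T$ be the smallest space that contains the products $f\sigma_j$ and is invariant under $\varphi\mapsto f\varphi'$, for all $f\in\mathfrak g$. Then every $\varphi\in\mathcal T$ vanishes at $0$ and $1$, and $\varphi'\in\cS(\sigma)$.

If $\beta$ has bounded variation and is orthogonal to $\cS(\sigma)$, its derivative belongs to the space $\mathcal M$ of finite signed measures on $(0,1)$ that annihilate $\mathcal T$. We show that $\mathcal M=\{0\}$.

Let $\Phi_t$ be the flow of some $f\in\mathfrak g$. For $\nu\in\mathcal M$ and $\varphi\in\mathcal T$, the function $t\mapsto\int_{(0,1)}\varphi\circ\Phi_t\,\dd\nu$ is analytic, and all its derivatives vanish at $0$. So $\mathcal M$ is invariant under the group generated by these flows. This group preserves order. It is transitive on $(0,1)$, because the absence of common zeros makes all its orbits open.

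\emph{Case 1: some $f\in\mathfrak g$ is positive on $(0,1)$.} In the coordinate $s=\int_{1/2}^x\dd x'/f$ the flow of $f$ is the translation of $\RR$. Take $\varphi=f\sigma_j\not\equiv0$, which lies in $L^1(\dd s)$. All its translates annihilate $\nu\in\mathcal M$, so $\hat\varphi\,\overline{\hat\nu}=0$.

Near $x=0$ write $f=cx^m(1+O(x))$. The solution $x(s)$ of $x'=f(x)$ extends holomorphically to a sector around $(-\infty,-R)$, for large $R$, and tends to $0$ at infinity there. To see this, use the variable $\log x$ if $m=1$ and $x^{1-m}$ if $m\geq2$; in this variable the equation says that the derivative is a nonzero constant plus $o(1)$. The same holds at $x=1$. Rotating the two tails of the Fourier integral into these sectors shows that $\hat\varphi$ is real analytic on $\RR\setminus\{0\}$. Since $\varphi$ is real and nonzero, $\hat\varphi$ vanishes identically on neither half-line. So the continuous function $\hat\nu$ vanishes on a dense set, and $\nu=0$.

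\emph{Case 2: every $f\in\mathfrak g$ has a zero in $(0,1)$.} Then $\dim\mathfrak g\geq3$. Dimension one would give a common zero. In dimension two, since commuting analytic fields are proportional, there would be a basis with $[\tilde f,f]=f$. At an interior zero of $f$ we would have $\tilde f\neq0$, and the bracket would vanish to lower order than $f$, which is absurd.

Hence some nonzero $f\in\mathfrak g$ has at least two interior zeros. Let $x_1<x_2$ be the first two, and choose the sign so that $f>0$ on $(0,x_1)$. For $\nu\in\mathcal M$, the measures $(\Phi_t)_*\nu$ converge as $t\to\pm\infty$, against continuous functions vanishing at $0$ and $1$, to finitely supported elements of $\mathcal M$.

Suppose that $\nu\in\mathcal M$ is nonzero and finitely supported. By transitivity we may assume that $x_1$ is the largest point of its support. Letting $t\to-\infty$ shows that $\delta_{x_1}\in\mathcal M$. This is impossible, because $\sigma_j^2\in\mathcal T$ and some $\sigma_j(x_1)\neq0$.

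For a general $\nu\in\mathcal M$, the limit as $t\to+\infty$ is therefore zero. So $\nu$ gives mass zero to the basin of $x_1$, which is either $(0,x_1]$ or $(0,x_2)$. By transitivity, either $\nu((0,x])=0$ for all $x\in(0,1)$, or $\nu((0,x))=0$ for all $x\in(0,1)$. In both cases $\nu=0$.
\end{proof}

\section{Invariant measures}\label{sec:inv}

\subsection{Existence and moment bounds}
\begin{proof}[Proof of Theorem \ref{thm:exist}]
By Proposition \ref{prop:lyap}, for every $\eps>0$ there is a closed ball of $\XX$ to which all the measures $T^{-1}\int_1^{T+1}\Ma_t(0,\cdot)\,\dd t$ give mass at least $1-\eps$. These balls are compact in $B$, and $\Ma_t$ is Feller on $B$. The Krylov--Bogoliubov theorem gives an invariant measure, and by the portmanteau theorem it is carried by $\XX$.

Let $\mu$ be any invariant probability measure on $\XX$. For $R>0$ and $t\geq1$, Proposition \ref{prop:lyap}(ii) gives
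\[
\int_\XX(\cV^2\wedge R)\,\dd\mu\leq\int_\XX\big((C\e^{-ct}\cW+C)\wedge R\big)\,\dd\mu.
\]
Letting $t\to\infty$ and then $R\to\infty$, we get $\int_\XX\cV^2\dd\mu<\infty$. Since $\|\rho_x\|^2_{L^2(\dd x)}=\int\e^{-3h}h_y^2$, Proposition \ref{prop:lyap}(i) gives the moment bound.

Finally, let $\mathcal E=E+\frac12\|w\|^2+\int e(v)$ and $\cD_1=\cD_0+\gamma\int ph_y^2$. In Eulerian variables, $\cD_1$ is the integrand in \eqref{eq:diss}. By \eqref{eq:lag} and \eqref{eq:energy},
\[
\dd\mathcal E+\cD_1\,\dd t=\sum_j\|\sigma_j(X)\|^2\dd t+\dd M.
\]
Hence $\int_\XX(\cD_1\wedge R)\,\dd\mu\leq\int_\XX((\mathcal E/T+\|\sigma\|^2_{L^\infty})\wedge R)\,\dd\mu$ for all $T,R>0$. Let $T\to\infty$ and then $R\to\infty$.
\end{proof}

\subsection{A local coupling}
From now on $\sigma^0$ is either saturating or zero. We apply Propositions \ref{prop:lyap} and \ref{prop:lip} with $\mathsf s=\|\sigma^0\|_\SSS+1$. A \emph{coupling} over $[0,n]$ is a pair of paths $\zeta,\zeta'$, each with the law of $\sum_j\sigma_jW^j$, that drive the solutions starting from $U_0$ and $U_0'$. It is \emph{synchronous} if $\zeta=\zeta'$. For every coupling,
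\begin{equation}\label{eq:Sigma}
\E\Sigma_n\leq\vartheta\Sigma_0+C_0,\qquad \E\Sigma_n^2\leq C\Sigma_0^2,\qquad n\geq1.
\end{equation}
For $0<\alpha\leq\alpha_0$ and $x\geq0$ we have $x^\alpha\leq1+(\alpha/\alpha_0)x^{\alpha_0}$. So Proposition \ref{prop:lip} gives, for the synchronous coupling,
\begin{equation}\label{eq:sync}
\E[\Delta_1^\alpha\Sigma_1]\leq\Delta_0^\alpha\big((\vartheta+C\alpha)\Sigma_0+C_0\big),\qquad \E[\Delta_n^\alpha\Sigma_n]\leq C^n\Delta_0^\alpha\Sigma_0.
\end{equation}
Fix $\alpha\leq\alpha_0/4$, $\vartheta_1\in(1/2,1)$ and $R_0$ such that
\begin{equation}\label{eq:R0}
(\vartheta+C\alpha)\Sigma+C_0\leq\vartheta_1\Sigma\qquad\text{for all }\Sigma\geq R_0.
\end{equation}

\begin{lemma}\label{lem:local}
For every $\bar U\in\XX$ and $\eps>0$ there are $n\geq1$ and $\delta\in(0,1/2)$ with the following property. If $\|\sigma-\sigma^0\|_\SSS<\delta$, $|U_0-\bar U|<\delta$, $|U_0'-\bar U|<\delta$ and $\Sigma_0\leq R_0$, then some coupling satisfies $\E\Delta_n^{2\alpha}\leq\eps\Delta_0^{2\alpha}$.
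\end{lemma}

\begin{proof}
Use Proposition \ref{prop:control} if $\sigma^0$ is saturating, and Lemma \ref{lem:free}(ii) if $\sigma^0=0$. In either case we find $n$ and a positive continuous function $\kk$ on $\ZZ_n$ such that, under the law of the noise $\sigma^0$:
\begin{itemize}
\item $\E(4\kk)^{2\alpha}\leq\eps/4$;
\item for almost every $\bar\zeta$ there is a finite set $\mathcal N$ of controls such that, for each unit vector $\dot U$, some $f\in\mathcal N$ satisfies $|D\Psi_n(\bar U,\bar\zeta)(\dot U,\zeta^{\sigma^0,f})|\leq\kk(\bar\zeta)$.
\end{itemize}
Let $\eps'>0$, and choose a compact set of such paths $\bar\zeta$ of probability at least $1-\eps'$. Since $\Psi_n$ is $C^1$, we can cover it by finitely many open balls $O_1,\dots,O_N$, with centers $\bar\zeta_i$ and associated sets $\mathcal N_i$, such that $\kk(\bar\zeta_i)\leq2\kk$ on $O_i$ and the following holds for small $\delta$. Given $\sigma,U_0,U_0'$ as in the statement, there are $f^i\in\mathcal N_i$ with
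\begin{equation}\label{eq:shift}
\big|\Psi_n(U_0',\zeta+\Delta_0\zeta^{\sigma,f^i})-\Psi_n(U_0,\zeta)\big|\leq2\kk(\bar\zeta_i)\,\Delta_0\qquad\text{for all }\zeta\in O_i.
\end{equation}
Take Lipschitz functions $\chi_0,\dots,\chi_N\geq0$ on $\ZZ_n$ with sum $1$, such that $\chi_i$ vanishes outside $O_i$ for $i\geq1$ and $\chi_0$ vanishes on the compact set. The expectation of a bounded Lipschitz function of $\zeta$ is continuous in $\sigma\in\SSS$. So, after decreasing $\delta$,
\[
\E\chi_0(\zeta)\leq2\eps',\qquad \E\sum_{i\geq1}\chi_i(\zeta)\,(2\kk(\bar\zeta_i))^{2\alpha}\leq\eps/3.
\]

Given $\zeta$, pick an index $i$ with probability $\chi_i(\zeta)$, and put $\zeta''=\zeta+\Delta_0\zeta^{\sigma,f^i}$, where $f^0=0$. For Borel $\Phi$ with $|\Phi|\leq1$, the Lipschitz continuity of the $\chi_i$ and the Cameron--Martin theorem give
\[
\E\Phi(\zeta'')=\sum_i\E(\chi_i\Phi)(\zeta+\Delta_0\zeta^{\sigma,f^i})+O(\Delta_0)=\E\Phi(\zeta)+O(\Delta_0).
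\]
The implied constant depends only on the $\chi_i$, the $\mathcal N_i$, $n$ and $\mathsf s$. Thus the laws of $\zeta''$ and $\zeta$ are $O(\Delta_0)$ apart in total variation. By a maximal coupling, there is a path $\zeta'$ with the law of $\zeta$ such that $\Prb(\zeta'\neq\zeta'')\leq C'\Delta_0$.

We use the coupling $(\zeta,\zeta')$. When $\zeta'=\zeta''$ and $i\geq1$, apply \eqref{eq:shift}. When $\zeta'=\zeta''$ and $i=0$, the two noises agree, and we apply the Cauchy--Schwarz inequality and \eqref{eq:sync} with exponent $4\alpha$. Otherwise use $\Delta_n\leq1$. This gives
\[
\E\Delta_n^{2\alpha}\leq\Big(\frac\eps3+(2\eps'C^nR_0)^{1/2}+C'\Delta_0^{1-2\alpha}\Big)\Delta_0^{2\alpha}.
\]
Choose first $\eps'$ and then $\delta$ so that each of the last two terms is at most $\eps/3$.
\end{proof}

\subsection{Exponential mixing}
\begin{proof}[Proof of Theorem \ref{thm:mix}]
We show that the conclusion holds for all $\sigma$ in an open neighborhood of $\sigma^0$, and we let $\mathfrak M$ be the union of these neighborhoods. This set is dense: replacing one $\sigma_j$, with $j$ large, by a small nonzero multiple of $\sin(\pi x)$ makes any $\sigma$ saturating.

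\emph{Step 1: contraction of nearby states.} The set $\{\cV\leq R_0\}$ lies in a closed ball $\mathcal C$ of $\XX$, which is compact in $B$. By \eqref{eq:Sigma} and the Cauchy--Schwarz inequality, the coupling of Lemma \ref{lem:local} satisfies $\E[\Delta_n^\alpha\Sigma_n]\leq C\sqrt\eps R_0\Delta_0^\alpha$, with $C$ independent of $n$. Choose $\eps$ with $C\sqrt\eps R_0\leq1$, and cover $\mathcal C$ by finitely many balls of radius $\delta(\bar U)/2$ centered at points $\bar U\in\mathcal C$. We obtain $\delta_0\in(0,1)$ and $n_1$ such that the following holds when $\|\sigma-\sigma^0\|_\SSS<\delta_0$. If $\Delta_0<\delta_0$ and $\Sigma_0\leq R_0$, then there are $n\leq n_1$ and a coupling with
\[
\E[\Delta_n^\alpha\Sigma_n]\leq\vartheta_1\Delta_0^\alpha\Sigma_0.
\]
If $\Sigma_0\geq R_0$, the same inequality holds with $n=1$, by \eqref{eq:sync} and \eqref{eq:R0}.

Fix such a $\sigma$, and define
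\[
d=1\wedge\big(\delta_0^{-\alpha}\Delta^\alpha\Sigma\big),\qquad \hat d=\sqrt{d\,(1+\varpi\Sigma)},
\]
where $\varpi>0$ will be small. If $d_0<1$, then $\Delta_0<\delta_0$, so there are $n\leq n_1$ and a coupling with $\E d_n\leq\vartheta_1d_0$.

\emph{Step 2: contraction of all states.} A centered Gaussian measure charges every ball around the origin. By Lemma \ref{lem:free}(i) there are therefore $n_2$ and $p_0>0$ such that the synchronous coupling satisfies $\E d_{n_2}\leq1-p_0$ whenever $\Sigma_0\leq R_0$. Since $(\E\hat d_n)^2\leq\E d_n\cdot(1+\varpi\E\Sigma_n)$, we get from \eqref{eq:Sigma} and \eqref{eq:R0}
\[
\frac{(\E\hat d_n)^2}{\hat d_0^{\,2}}\leq
\begin{cases}
\vartheta_1(1+\varpi C_0)&\text{if }0<d_0<1,\text{ with }n\text{ as in Step 1},\\[2pt]
(1+\varpi\vartheta_1R_0)/(1+\varpi R_0)&\text{if }d_0=1\text{ and }\Sigma_0\geq R_0,\text{ with }n=1,\\[2pt]
(1-p_0)(1+\varpi C_0)&\text{if }d_0=1\text{ and }\Sigma_0<R_0,\text{ with }n=n_2.
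\end{cases}
\]
For small $\varpi$, all three bounds are at most $\vartheta_2^2$ for some $\vartheta_2<1$. Put $n_*=\max(n_1,n_2)$.

Let $\varphi$ be bounded, with $|\varphi(U)-\varphi(U')|\leq\Delta(U,U')^{1/2}$. Note that $\Delta^{1/2}\leq\hat d$. Set
\[
a(n)=\sup_{U\neq U'}\frac{|\Ma_n\varphi(U)-\Ma_n\varphi(U')|}{\hat d(U,U')}.
\]
By \eqref{eq:Sigma} and \eqref{eq:sync}, $a(n)\leq C$ for $n\leq n_*$. For $n>n_*$, the semigroup property and the couplings above give $a(n)\leq\vartheta_2\max_{1\leq m\leq n_*}a(n-m)$. Hence $a(n)\leq C\e^{-cn}$.

Let $\mu$ be an invariant measure, and recall that $\int_\XX\cV\,\dd\mu<\infty$. Integrating in $U'$, we get $|\Ma_n\varphi(U)-\int_\XX\varphi\,\dd\mu|\leq C\cV(U)\e^{-cn}$. Write $t\geq1$ as $n+s$ with $s\in[1,2)$. Proposition \ref{prop:lyap}(ii) then gives
\begin{equation}\label{eq:mixB}
\Big|\Ma_t\varphi(U)-\int_\XX\varphi\,\dd\mu\Big|\leq C\cW(U)^{1/2}\e^{-ct},\qquad t\geq1.
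\end{equation}
Such functions $\varphi$ determine Borel probability measures on $\XX$, so $\mu$ is unique.

\emph{Step 3: return to Eulerian variables.} In this step $\rho$ and $u$ are functions of $x$. Put $\mathcal Q(U)=\|\rho\|_{H^1}+\|1/\rho\|_{L^\infty}+\|u_x\|_{L^2}$. If $\Delta=|U-U'|<1$, then \eqref{eq:osc} gives $\|h-h'\|_\infty+\|X-X'\|_\infty\leq C\Delta$. Evaluate both states at $x=X'(y)$, and use that $\rho$ and $u$ are $\frac12$-H\"older continuous with seminorms at most $\mathcal Q(U)$. We find
\[
\|\rho-\rho'\|_{L^\infty}+\|u-u'\|_{L^2}\leq C\mathcal Q(U)\Delta^{1/2}.
\]
Thus a function $\varphi$ as in the theorem satisfies $|\varphi(U)-\varphi(U')|\leq C\mathcal Q(U)\Delta^{1/2}$ for all $U,U'\in\XX$. For $R\geq1$, let
\[
\varphi_R(U)=\inf_{U'\in\XX}\big\{\varphi(U')+R\,\Delta(U,U')^{1/2}\big\}.
\]
Then $-1\leq\varphi_R\leq\varphi$, with $\varphi_R=\varphi$ where $C\mathcal Q\leq R$, and \eqref{eq:mixB} applies to $\varphi_R/R$. By Theorem \ref{thm:exist}, $\mu(C\mathcal Q>R)\leq CR^{-\theta}$ for some $\theta>0$. Therefore
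\[
\Ma_t\varphi(U)\geq\Ma_t\varphi_R(U)\geq\int_\XX\varphi\,\dd\mu-CR^{-\theta}-CR\,\cW(U)^{1/2}\e^{-ct}.
\]
Take $R=\e^{ct/2}$, and apply the same argument to $-\varphi$. This proves \eqref{eq:mix} for $t\geq1$, with $C(\rho_0,u_0)=C\cW(U_0)^{1/2}$. For $t\leq1$ the estimate is trivial.
\end{proof}

\end{document}
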